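\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,slashed}
\numberwithin{equation}{section}

\title[Back Reaction of the Dirac Sea]{Back Reaction of the Dirac Sea:\\ Blow-Up at the Landau Pole and Runaway-Free Solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prp}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\begin{abstract}
Maxwell's equations are coupled to the renormalized current of the retarded fermionic projector, without an ultraviolet cutoff. For every positive mass and every coupling, it is shown that a homogeneous current pulse of one sign, however weak, drives the vacuum to a singularity in finite time. For an arbitrary pulse along a fixed axis, the electric field is either global and bounded, or it diverges like $(t_*-t)^{-2}$ up to logarithms. Every such pulse has a global solution once a suitable, arbitrarily weak precursor is added. The breakdown also occurs for sources of compact support in space-time.
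\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In 1934, Dirac~\cite{D34} and Heisenberg~\cite{H34} proposed to use the finite part of the current of the Dirac sea as a source in Maxwell's equations. Finster and Tolksdorf~\cite{FT} describe the sea in a prescribed potential by the fermionic projector. They show that its retarded expansion respects the spatial normalization, and they compute the lowest fermion loops, which enter the field equations as quantum corrections~\cite{F14}. Here we insert the sum of all retarded loops into the field equations and ask how the sea evolves under its own field. The same equations are the usual description of back reaction in the Schwinger effect~\cite{Sch, CM, KESCM}.

Their linearization at the vacuum has an exponentially growing mode, which is the real-time form of the Landau pole (see~\cite{LP, KL}). This does not decide the fate of the nonlinear solutions, because pair creation and the Pauli principle might stop the growth. With a cutoff and an electrostatic interaction, the dynamics is indeed global~\cite{HLSp}. Removing the cutoff has been studied in the static case~\cite{HLSe, GLS}. For semiclassical equations without cutoff, the initial value formulation is discussed in~\cite{JKMS}, local existence in cosmology is proved in~\cite{MPS}, and the linearization of semiclassical gravity is analyzed in~\cite{GMMPS}. We know of no earlier theorem on the long-time behavior of the nonlinear, renormalized equations for the Dirac sea in four dimensions.

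We prove that the growth is not stopped, whatever the mass $m>0$ and the coupling. Every homogeneous pulse of one sign produces a singularity in finite time, and there are arbitrarily weak sources of compact support with no global smooth solution. For homogeneous pulses along a fixed axis we show that there is only one type of singularity. We also construct global solutions for pulses of any strength. They are the analogs of the runaway-free motions in Dirac's theory of the radiating electron~\cite{D38}.

The proof combines three observations. First, the spatial normalization turns the renormalized energy into an exact identity involving a sum of squares. It shows that the electric field cannot vanish at negative energy. Second, pairs created by a field of one sign are never annihilated again, and such a field cannot avoid creating them. Third, above the Landau scale the energy of these pairs forces the field to grow. The outcome resembles the negative-energy criterion of Glassey~\cite{G}, but no virial identity is used.

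All statements concern a classical electromagnetic field. We make no claim about quantum electrodynamics with quantized photons.

Section~\ref{seceq} introduces the equations and states the results. Section~\ref{seclocal} supplies local solutions. Section~\ref{secenergy} contains the energy identity, and Section~\ref{secpair} gives two lower bounds on pair creation. In Section~\ref{secblow} these are combined to prove the results for homogeneous fields. Section~\ref{secloc} treats sources of compact support.

\section{The Dirac Sea with Back Reaction} \label{seceq}
\subsection{The Field Equations}
We use the conventions of~\cite{FT}. Let $\A$ be a smooth real potential on Minkowski space $M$ which vanishes at early times. Set $\D = i\slashed{\partial}+\slashed{\A}$, and let $s^\wedge, s^\vee$ be the retarded and advanced Green's operators of $\D-m$. The vacuum kernel $P_m$ has the Fourier transform $(\slashed{k}+m)\,\delta(k^2-m^2)\,\Theta(-k^0)$. The retarded expansion of~\cite[Section~5.1]{FT} sums to
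\begin{equation} \label{Pdef}
P = (1-s^\wedge \slashed{\A})\, P_m\, (1-\slashed{\A}\, s^\vee)\:.
\end{equation}
To describe its singularities, write $\xi=x-y$ and
\[ T^{(0)} = -\frac{1}{8\pi^3 \xi^2}\:,\qquad
T^{(n)} = \frac{(-\xi^2/4)^{n-1}}{(n-1)!}\: \frac{\log(-\xi^2)}{32 \pi^3} \quad (n \geq 1)\:, \]
taken as boundary values from $\im \xi^0>0$. Let $V_0(x,y) = \exp(i\int_y^x \A)$, and let $V_n$ be the smooth solutions of
\begin{equation} \label{transport}
\big(\xi^i(\partial_i - i\A_i) + n\big) V_n = -(\D^2-m^2)\,V_{n-1}\:.
\end{equation}
The Hadamard parametrix is $H=(\D+m)\sum_{n=0}^N V_n T^{(n)}$. The difference $P-H$ is as often differentiable as we wish if $N$ is large (see~\cite{SZ, Z} and Lemma~\ref{lemstruct}). The current of Dirac and Heisenberg is
\[ j^i(x) = -2\pi \Tr\big(\gamma^i\,(P-H)(x,x)\big)\:. \]
It is smooth, gauge invariant and independent of large $N$. Its value at $x$ depends only on the potential in the closed past cone of $x$. For a conserved external current $\J$ and $\kappa_0 \in \R$, the {\bf field equations} are
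\begin{equation} \label{field}
\kappa_0 \big(\partial^i \partial_l \A^l - \Box \A^i\big) = j^i + \J^i\:.
\end{equation}

\subsection{Homogeneous Electric Fields}
Let $\A^i = A(t)\,\delta^i_3$ and $\J^i = J(t)\,\delta^i_3$ with $J \in C^\infty_0(\R)$, and put $E=\dot A$. For a mode of momentum $\vec p$ we write
\[ k = p_3+A\:,\quad \mu = \sqrt{m^2+p_1^2+p_2^2}\:,\quad \omega = \sqrt{k^2+\mu^2}\:,\quad
b = \frac{\mu}{2\omega^2}\:,\quad d\nu = \frac{2\,d^3p}{(2\pi)^3}\:. \]
The Dirac Hamiltonian of this mode consists of two copies of $\big(\begin{smallmatrix} k & \mu \\ \mu & -k \end{smallmatrix}\big)$. The Bloch vector of the occupied state therefore obeys $\dot{\vec n} = 2\vec h \times \vec n$ with $\vec h = (\mu,0,k)$. Writing $\vec n = -w\,\vec h/\omega + u\,(-k,0,\mu)/\omega - v\, e_2$, we obtain
\begin{equation} \label{bloch}
\dot u = 2bE\,w - 2\omega v\:,\qquad \dot v = 2\omega u\:,\qquad \dot w = -2bE\,u\:,
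\end{equation}
with $(u,v,w)=(0,0,1)$ at early times. The number $f=(1-w)/2 \in [0,1]$ is the probability that the mode contains a pair. The spatial normalization states that $|\vec n|=1$, or equivalently
\begin{equation} \label{norm}
4f = u^2+v^2+4f^2\:.
\end{equation}
We recall the reduction to the form used in~\cite{KESCM}.

\begin{Lemma} \label{lemreduce}
If $E$ is smooth, then locally uniformly in time
\begin{equation} \label{adiab}
u = \frac{b\dot E}{2\omega^2} + O(\omega^{-4})\:,\qquad v = \frac{bE}{\omega}+O(\omega^{-4})\:,\qquad f = O(\omega^{-4})\:.
\end{equation}
The field equations are equivalent to
\begin{equation} \label{eq}
\kappa \dot E + j + J = 0\:,\qquad j := \int \Big( \frac{2k}{\omega}\,f + 2\omega b\,u - \frac{b^2}{\omega}\,\dot E \Big)\, d\nu\:,
\end{equation}
where $\kappa-\kappa_0$ depends only on $m$.
\end{Lemma}
\begin{proof}
Put $z_1 = ibE/\omega$ and $z_{n+1} = \dot z_n/(2i\omega)$. Then $u+iv=z_1+z_2+z_3$, $w=1$ solves~\eqref{bloch} up to $O(\omega^{-4})$. Since the flow is isometric, \eqref{adiab} follows. In particular, the integral in~\eqref{eq} converges absolutely.

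Rotational symmetry gives $j^1=j^2=0$. For the other components we set $\xi = \varepsilon e_1$ and take the finite part, meaning the coefficient of $\varepsilon^0$, separately for $P$ and $H$. The finite part of $\Tr(\gamma^i H)$ is a polynomial in $m$ and the derivatives of $A$, homogeneous of dimension three. It is even in $m$, and by gauge covariance it does not change if a constant is added to $A$. Hence it is a multiple of $\dot E$.

Next, $-2\pi\Tr(\gamma^3P) = \int n_3\, e^{i\varepsilon p_1} d\nu$, and $n_3$ is the integrand in~\eqref{eq} plus $-k/\omega + b^2\dot E/\omega$. The first of these two terms is odd in $k$ and drops out. The second contributes a multiple of $\dot E$. Thus $j^3 = j+\text{const}\cdot \dot E$. Finally, $\Tr(\gamma^0P)=0$ for $\varepsilon \neq 0$, because two states are occupied for each $\vec p$. So $j^0$ is a multiple of $\dot E$. It vanishes because a rotation by $\pi$ about $e_1$ reverses $E$ and preserves $j^0$.
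\end{proof}

Physically, $\kappa=1/e^2$ with the renormalized charge $e$. We allow any $\kappa \in \R$. The reflection $k \to -k$ shows that~\eqref{eq} is invariant under $(E,J) \to (-E,-J)$; this is the form which Furry's theorem takes here. We define the {\bf energy} $\E$, the {\bf displacement field} $-Q$ and the {\bf conduction current} $j_c$ by
\begin{gather*}
\E = \frac{\kappa}{2}E^2 + \int \Big( 2\omega f - \frac{b^2E^2}{2\omega} \Big) d\nu\:,\qquad
Q = -\kappa E - \int b\,\eta\: d\nu\:,\qquad \eta := v-\frac{bE}{\omega}\:,\\
j_c = \int \Big( \frac{2k}{\omega}\,f - E\,v\,\partial_k b \Big)\, d\nu\:.
\end{gather*}
These integrals converge by~\eqref{norm} and~\eqref{adiab}. Differentiating with~\eqref{bloch} and using $\int \partial_k(b^2/\omega)\,d\nu=0$, we find $\dot \E = E\,(\kappa\dot E+j)$ and $\dot Q = j_c-(\kappa \dot E+j)$. Hence solutions satisfy
\begin{equation} \label{balance}
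\dot \E = -EJ\:,\qquad \dot Q = J+j_c\:,
\end{equation}
and the second equation is equivalent to~\eqref{eq}.

\subsection{Statement of the Results}
Fix $m>0$ and $\kappa \in \R$. By Proposition~\ref{prplocal}, each $J \in C^\infty_0(\R)$ determines a unique maximal smooth solution of~\eqref{eq} which vanishes at early times. We denote its interval of existence by $(-\infty,t_*)$.

\begin{Thm}[blow-up] \label{thmblow}
If $J \geq 0$ and $J \not\equiv 0$, then $t_*<\infty$ and $E(t) \to +\infty$ as $t \to t_*$. For an arbitrary $J$, one has $t_*<\infty$ whenever the energy is negative after the source has been switched off.
\end{Thm}

\begin{Thm}[classification] \label{thmclass}
For every $J \in C^\infty_0(\R)$ exactly one of the following holds.
\begin{itemize}
\item[(a)] $t_*=\infty$. The field $E$ and the pair density $\int f\,d\nu$ are bounded in terms of $m$, $\kappa$ and $\|J\|_{L^1}+\|J\|_{L^\infty}$.
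\item[(b$_\pm$)] $t_*<\infty$. The pair density tends to infinity, and near $t_*$
\[ c\,\Lambda^{-1} \leq \pm (t_*-t)^2\,E(t) \leq C\,\Lambda^{3/2}\:,\qquad \Lambda := \log\frac{1}{t_*-t}\:. \]
\end{itemize}
Each of {\rm (b$_+$)} and {\rm (b$_-$)} persists under uniformly small changes of $J$ supported in a fixed compact interval.
\end{Thm}

\begin{Thm}[runaway-free solutions] \label{thmglobal}
Let $J, J_1 \in C^\infty_0(\R)$ with $J_1 \geq 0$ and $J_1 \not\equiv 0$. For every sufficiently large $s$ there is $\lambda \in (-1,1)$ such that the solution with source $J(t)+\lambda J_1(t+s)$ is global and bounded.
\end{Thm}

\noindent Here $J$ may be arbitrarily strong and $J_1$ arbitrarily weak. The last result assumes no symmetry of the solution.

\begin{Thm}[localized sources] \label{thmloc}
Suppose that $J$ vanishes for $t \leq 0$ and that $t_*<\infty$. Let $\vec V \in C^\infty_0(\R^3,\R^3)$ be divergence-free and equal to $e_3$ for $|\vec x| \leq t_*$. Then~\eqref{field} with $\J=(0,J\vec V)$ has no solution which vanishes for $t \leq 0$ and is smooth near the closed past cone of $(t_*,\vec 0)$. In particular, there are conserved sources in $C^\infty_0(M)$, arbitrarily small in every $C^n$-norm, with no global smooth solution.
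\end{Thm}

\noindent In the last statement, the support of the source grows as its amplitude decreases.

\section{Local Solutions} \label{seclocal}
We rewrite~\eqref{eq} as a Volterra equation by inverting a logarithmic operator, an idea also used in~\cite{MPS}. Choose the origin of time before the support of $J$, and fix $t_1>0$. We work with continuous functions on $(-\infty,t_1]$ which vanish for $t \leq 0$, with the sup-norm. A map is {\em causal} if its value at time $t$ depends only on its argument up to time $t$. Let $\log(\partial_t)$ be the causal convolution with Laplace symbol $\log s$.

\begin{Lemma} \label{lemvolt}
For smooth real $E$,
\[ Q = \frac{1}{6\pi^2}\,\log(\partial_t)\,E + \Rem_0[E]\:. \]
The maps $\Rem_0$ and $j_c$ extend to causal holomorphic maps from the set of continuous $E$ with $|\im E|<m/(2t_1)$ into the bounded functions. They are bounded on bounded sets and vanish at $E=0$.
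\end{Lemma}
\begin{proof}
Restrict $E$ to a bounded set. As $|\im k| \leq m/2$, the functions $\omega$ and $b$ are holomorphic in $E$, and $\im \omega$ is bounded. By Gr\"onwall's inequality, $u,v,w$ are holomorphic in $E$ and bounded uniformly in $\vec p$. So the modes with $r:=|\vec p| \leq R$ give contributions of the required type.

For $r>R$ with $R$ large, put $y=p_3/r$. Then $d\nu = r^2\,dr\,dy/(2\pi^2)$, and $\omega = r+yA+O(r^{-1})$ has an expansion in powers of $1/r$. Duhamel's formula gives first $u,v=O(r^{-1})$ and $w=1+O(r^{-2})$, and then
\[ u \pm iv = \frac{\mu}{r^2} \Big\{ \int_0^t e^{\pm 2ir(t-s)} \Big( e^{\pm 2iy\int_s^t A} + \frac{g^\pm(t,s,y)}{r} \Big) E(s)\,ds + O(r^{-2}) \Big\} \]
with bounded functions $g^\pm$. By Plancherel's theorem in $r$, the functions $u$ and $v$ are bounded in $L^2(d\nu)$. In view of~\eqref{norm} and $\partial_kb=O(r^{-2})$, this bounds $j_c$. Moreover,
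\begin{align*}
b\,\eta\,d\nu = \frac{1-y^2}{4\pi^2} \Big\{ \int_0^t \sin\Big( 2r(t-s)+2y\int_s^t A \Big) E(s)\,ds - \frac{E(t)}{2r} \Big\}\,dr\,dy& \\
+ \Big( \frac{Z}{r} + O(r^{-2}) \Big)\,dr\,dy&\:,
\end{align*}
where $Z$ is bounded in $L^2(dr)$. The second line has a bounded integral.

We integrate the first line with a factor $e^{-\delta r}$ and let $\delta \searrow 0$. Omitting the term $2y\int_s^tA$ causes a bounded error, because $\int_R^\infty e^{\pm 2ir(t-s)-\delta r}dr$ is $O(1/(t-s))$, whereas $e^{\pm 2iy\int_s^tA}-1$ is $O(t-s)$. Extending the integral of the sine to $0<r<R$ causes another bounded error. What remains is linear, with Laplace symbol
\[ \frac{1}{3\pi^2} \lim_{\rho \to \infty} \Big( \int_0^\rho \frac{2r\,dr}{s^2+4r^2} - \int_R^\rho \frac{dr}{2r} \Big) = -\frac{1}{6\pi^2}\,\log\frac{s}{2R}\:. \]
All error terms are pointwise limits of uniformly bounded holomorphic functions of $E$, so they are holomorphic.
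\end{proof}

\begin{Prp} \label{prplocal}
Equation~\eqref{eq} has a unique maximal smooth solution vanishing at early times. If $t_*<\infty$, then $E$ is unbounded. On compact subintervals of $(-\infty,t_*)$, the functions $E$ and $Q$ exist for nearby sources and depend continuously on $J$. If $J \geq 0$ and $J \not\equiv 0$, then $E>0$ immediately after the time $\inf\supp J$.
\end{Prp}
\begin{proof}
The function $\V(t) = 6\pi^2\int_0^\infty t^{\alpha-1}/\Gamma(\alpha)\,d\alpha$ is positive and locally integrable on $t>0$, with Laplace transform $6\pi^2/\log s$. Put $I=\int_0^t J$ and $\Rem = \int_0^t j_c-\Rem_0$. By~\eqref{balance} and Lemma~\ref{lemvolt}, the equation becomes
\begin{equation} \label{volt}
E = \V * \big( I+\Rem[E] \big)\:.
\end{equation}
Cauchy's estimates and causality give, on bounded sets of real functions,
\begin{equation} \label{lip}
\big|\Rem[E](t)-\Rem[E'](t)\big| \leq C \sup_{s \leq t}|E(s)-E'(s)|\:.
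\end{equation}
Since $\int_0^\delta \V \to 0$ as $\delta \to 0$, the contraction principle gives a unique maximal continuous solution. If it is bounded on a finite interval, it is uniformly continuous by~\eqref{volt} and can be continued.

The derivative of the right side of~\eqref{volt} with respect to $E$ is a contraction in the norm $\sup e^{-\rho t}|E|$ for large $\rho$. By the implicit function theorem, $E$ depends smoothly on $I$, and so does $Q=I+\int j_c$. The equation commutes with time translations, and the translates of $I$ form a smooth curve. Hence $E$ is smooth.

For the last claim, move the origin to $\inf\supp J$. Then $E_0=\V*I$ is positive and increasing for $t>0$. By~\eqref{lip}, $|E-E_0|(t) \leq o(1)\sup_{s \leq t}|E(s)|$ as $t \searrow 0$. Thus $E=E_0\,(1+o(1))$.
\end{proof}

\section{The Energy and the Displacement Field} \label{secenergy}
From now on, $c$ and $C$ denote positive constants which depend only on $m$, $\kappa$ and a bound for $\|J\|_{L^1}+\|J\|_{L^\infty}$.

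\subsection{An Exact Identity}
For $K>m$ we define
\begin{gather*}
L_K = \int_{\omega<K} \frac{b^2}{\omega}\,d\nu - \kappa\:,\qquad Q_K = Q+\int_{\omega<K} b\,v\,d\nu\:,\qquad Y = \int 2\omega f^2\,d\nu\:,\\
U_K = \int_{\omega<K} 2\omega f\,d\nu + \int_{\omega>K} \frac{\omega}{2}\,\big( u^2+\eta^2+4f^2 \big)\,d\nu\:.
\end{gather*}
The number $L_K$ is independent of time, and $L_K = (6\pi^2)^{-1}\log K+O(1)$ as $K \to \infty$. Its positivity for large $K$ expresses the Landau pole. Clearly $0 \leq Y \leq U_K$ and $|Q_K-Q| \leq CK^2$.

\begin{Lemma} \label{lemid}
At every time,
\begin{align}
L_K E &= Q_K + \int_{\omega>K} b\,\eta\,d\nu\:, \label{const} \\
\tfrac12 L_KE^2+U_K &= \E+E\,Q_K\:. \label{id}
\end{align}
At a zero of $E$ one has $\E = \int 2\omega f\,d\nu \geq Y \geq 0$.
\end{Lemma}
\begin{proof}
Equation~\eqref{const} and the last claim restate the definitions. Using~\eqref{const},
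\[ \E+EQ_K = \tfrac12 L_KE^2 + \int_{\omega<K} 2\omega f\,d\nu + \int_{\omega>K} \Big( 2\omega f - bEv+\frac{b^2E^2}{2\omega} \Big) d\nu\:. \]
By~\eqref{norm}, the last integrand equals $\frac{\omega}{2}(u^2+\eta^2+4f^2)$.
\end{proof}

\subsection{Estimates for Strong Fields}
To a large number $q$ we associate
\begin{equation} \label{scales}
\ell = \log q\:,\qquad K = q^{1/2}\,\ell^{-1/4}\:,\qquad \sigma = \sigma(q) = \big( 12\pi^2 q/\ell \big)^{1/2}\:.
\end{equation}
Thus $K$ is a constant multiple of $\sigma\ell^{1/4}$, and $q/L_K = \sigma^2(1+o(1))$. Here and below, $o(\cdot)$ refers to $q \to \infty$.

\begin{Lemma} \label{lembounds}
Let $q$ be large.
\begin{itemize}
\item[(i)] If $|Q| \leq 2q$ on $(-\infty,t]$, then $|E|+|\E| \leq C\sigma^2$ there.
\item[(ii)] On any time interval on which $|Q| \leq 2q$ and $\E \leq q^{3/2}$,
\[ |E| \leq C\sigma^2\:,\qquad Y \leq U_K \leq CK^4\:,\qquad |\dot Q|+\int f\,d\nu \leq CK^3\:, \]
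and there is a function $X$ such that
\begin{equation} \label{average}
L_KE = Q-\dot X+O(K^2)\:,\qquad |X| \leq CK\:.
\end{equation}
\end{itemize}
\end{Lemma}
\begin{proof}
In both cases $|Q_K| \leq 3q$.

(i) Let $S$ be the maximum of $|E|$ up to time $t$. By~\eqref{balance}, $|\E| \leq CS$. Where the maximum is attained, \eqref{id} gives $\frac12L_KS^2 \leq (C+3q)\,S$.

(ii) Completing the square in~\eqref{id} gives
\[ \tfrac12L_K\,(E-Q_K/L_K)^2+U_K = \E+Q_K^2/(2L_K) \leq CK^4\:. \]
This bounds $E$ and $U_K$. In particular $|E| \leq CK^2$. By the Schwarz inequality,
\begin{equation} \label{schwarz}
\int_{\omega>K} \omega^{-n}\,\big( |u|+|\eta|+f \big)\,d\nu \leq CK^{3-n} \qquad (n=2,3)\:.
\end{equation}
The modes with $\omega<K$ have measure at most $CK^3$. For the others, \eqref{norm} gives $2f \leq u^2+\eta^2+4f^2+b^2E^2/\omega^2$. Hence $\int f\,d\nu \leq CK^3$. Since $|\partial_kb| \leq \omega^{-2}$, \eqref{schwarz} also gives $\int |v\,\partial_kb|\,d\nu \leq CK$. Therefore $|\dot Q| = |J+j_c| \leq CK^3$.

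Let $\chi$ be a smooth function of $\omega/K$ with $\chi=0$ for $\omega \leq K$ and $\chi=1$ for $\omega \geq 2K$. Put $X=\int \chi\,b\,u/(2\omega)\,d\nu$, so that $|X| \leq CK$ by~\eqref{schwarz}. The first equation in~\eqref{bloch} reads $\dot u = -2\omega\eta-4bEf$. Thus
\[ \dot X+\int \chi\,b\,\eta\,d\nu = E\int \Big( u\;\partial_k\frac{\chi b}{2\omega} - \frac{2\chi b^2}{\omega}\,f \Big) d\nu = O(K^2)\:, \]
again by~\eqref{schwarz}. The modes with $K<\omega<2K$ contribute $O(K^2)$ to $\int |b\eta|\,d\nu$. Now~\eqref{average} follows from~\eqref{const}.
\end{proof}

Although $E$ might oscillate rapidly, \eqref{average} determines its mean over the time $1/\sigma$.

\begin{Lemma} \label{lemwindow}
Suppose that $q=Q(t_0)$ is large and that $|Q| \leq q^{5/4}$ on $(-\infty,t_0]$. Then the solution exists up to $t_0+1/\sigma$, and $|\E| \leq \sigma^3$ up to this time. On $[t_0,t_0+1/\sigma]$, the bounds of Lemma~\ref{lembounds}\,(ii) hold, and
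\[ Q = q\,(1+o(1))\:,\qquad A(t)-A(t_0) = \sigma^2\,(t-t_0)+o(\sigma)\:. \]
\end{Lemma}
\begin{proof}
As long as $|Q| \leq 2q$ after $t_0$, Lemma~\ref{lembounds}\,(i), applied to $q^{5/4}$, gives $|\E| \leq Cq^{5/4} \leq \sigma^3 \leq q^{3/2}$. So part~(ii) applies. During the time $1/\sigma$, the function $Q$ changes by at most $CK^3/\sigma \leq Cq\,\ell^{-1/4}$. Thus $|Q| \leq 2q$ persists, $E$ stays bounded, and the solution continues. Integrating~\eqref{average} gives the formula for $A$, because $(K^2/\sigma+K)/L_K = o(\sigma)$.
\end{proof}

\section{Pair Creation} \label{secpair}
Let $\beta \in [0,\pi]$ be the angle between $\vec n$ and $-\vec h$, so that $f=\sin^2(\beta/2)$. Let $\theta=\arctan(k/\mu)$, and let $\gamma$ be the angle between $\vec n$ and $e_3$. Since $\vec n$ rotates about $\vec h$, we have almost everywhere
\begin{equation} \label{angles}
|\dot\beta| \leq |\dot\theta|\:,\qquad |\dot\gamma| \leq 2\mu\:.
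\end{equation}
While $E$ has one sign, $\theta$ is monotone. Then the first bound does not depend on the size or the regularity of $E$.

\subsection{Strong Fields}
\begin{Lemma} \label{lemcreate}
In the setting of Lemma~\ref{lemwindow}, there are a time $t' \in [t_0,t_0+1/\sigma]$ with $E(t')>0$ and a set $\Omega$ of modes such that
\[ \nu(\Omega) \geq c\,\sigma^3\:,\qquad -\tfrac58\,\sigma \leq k(t_0) \leq -\tfrac38\,\sigma \quad \text{on } \Omega\:, \]
with the following property. If $E \geq 0$ on $[t',t]$, then $f(t) \geq 1/2$ and $k(t) \geq \sigma/4$ on $\Omega$.
\end{Lemma}
\begin{proof}
By Lemma~\ref{lemwindow}, there are times $t''$ in the first sixteenth and $t'$ in the last sixteenth of the interval at which $E>0$. Consider the modes with $k(t_0)$ in the stated range and $\mu \leq \sigma/100$. Their measure is at least $c\,\sigma^3$, and they satisfy $k(t'') \leq -\sigma/4$ and $k(t') \geq \sigma/4$.

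Let $s$ be the last zero of $E$ before $t''$. It exists because $E$ vanishes at early times. On $[s,t'']$ the function $k$ increases, so $\omega(s) \geq \sigma/4$ for our modes. At time $s$, Lemma~\ref{lemid} gives $\int 2\omega f\,d\nu = \E \leq \sigma^3$. Hence those of our modes with $\beta(s)>1$ have measure at most $C\sigma^2$. Let $\Omega$ consist of the others.

On $[s,t'']$ the vector $-\vec h$ stays within the angle $0.04$ of $e_3$, and $\theta$ is monotone. By~\eqref{angles}, $\gamma(t'') \leq 1.08$, and thus $\gamma(t') \leq 1.1$. On $[t',t]$ the vector $+\vec h$ stays within the angle $0.04$ of $e_3$, and $\theta$ is again monotone. Therefore $\pi-\beta(t) \leq 1.18<\pi/2$.
\end{proof}

\subsection{Fields of Arbitrary Strength}
For $E \ll m^2$, the previous argument gives nothing. In this regime we exclude the total absence of pair creation by analytic continuation in the transverse mass $\mu$.

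\begin{Lemma} \label{lemanalytic}
Suppose that the solution is global and that $E$ lies between two positive constants for large $t$. Then $Y(t) \to \infty$ as $t \to \infty$.
\end{Lemma}
\begin{proof}
For each mode, $\omega \to \infty$, and $f$ has a limit $f_\infty$ by~\eqref{angles}. By Fatou's lemma, it suffices to show that $f_\infty>0$ on a set of positive measure.

Fix $p_3<0$. Keeping $A$ fixed, consider the equation $i\dot\psi = \big(\begin{smallmatrix} k & \mu \\ \mu & -k \end{smallmatrix}\big)\psi$ for complex $\mu$ within the distance $\delta$ of an interval $[0,\mu_0]$. The initial value, at a time before the source starts, is the lower eigenvector $(\omega-k,-\mu)/\sqrt{2\omega(\omega-k)}$. It is holomorphic in $\mu$ for small $\delta$ because $p_3<0$. So $\psi(t)$ is holomorphic in $\mu$.

For $t \geq t_2$ with $t_2$ large, $k$ is comparable to $t$, and the normalized eigenvectors $e_\pm$ are holomorphic in $\mu$. Write
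\[ \psi = \alpha_+\,e^{-i\varphi}\,e_+ + \alpha_-\,e^{i\varphi}\,e_-\:,\qquad \varphi = \int_{t_2}^t \omega\:. \]
Then $|\dot\alpha_\pm| = |bE\,e^{\pm 2i\varphi}\,\alpha_\mp|$. We have $bE=O(t^{-2})$ and $\im\omega=O(\delta/t)$. For small $\delta$ it follows that $e^{\pm 2i\varphi}=O(t^{1/2})$, so the coefficients are integrable in time. Thus $\alpha_+$ converges uniformly to a holomorphic function $\alpha_\infty(\mu)$, and $f_\infty=|\alpha_\infty|^2$ for real $\mu$.

For $\mu=0$ the solution stays proportional to $(1,0)$, which is the upper eigenvector once $k>0$. Hence $|\alpha_\infty(0)|=1$, and the zeros of $\alpha_\infty$ are isolated. As $\mu_0$ is arbitrary, $f_\infty>0$ for almost all modes with $p_3<0$.
\end{proof}

\section{Blow-Up and Global Solutions} \label{secblow}
\subsection{A Point of No Return}
\begin{Prp} \label{prpreturn}
There is $q_*$, depending only on $m$, $\kappa$ and the bound for $J$, with the following property. Let $q_0 \geq q_*$, let $t_0$ be the first time at which $|Q|=q_0$, and suppose that $Q(t_0)>0$. Then case~{\rm (b$_+$)} of Theorem~\ref{thmclass} occurs, and $Q \to +\infty$.
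\end{Prp}
\begin{proof}
Define recursively $q_n=Q(t_n)$, $\sigma_n=\sigma(q_n)$ and $t_{n+1}=t_n+1/\sigma_n$. Lemmas~\ref{lemwindow} and~\ref{lemcreate} apply at $t_0$. Let $t'$ be the resulting time in $[t_0,t_1]$. We show by induction that these lemmas apply at every $t_n$ and that $E>0$ after $t'$.

Suppose that they apply at $t_0,\dots,t_n$, giving sets $\Omega_0,\dots,\Omega_n$, and that $E>0$ on $[t',t_n]$ if $n \geq 1$. By Lemma~\ref{lemwindow}, for $i \leq n$ we have
\begin{equation} \label{steps}
\sigma_{i+1} = \sigma_i\,(1+o(1))\:,\qquad A(t_{i+1})-A(t_i) = \sigma_i\,(1+o(1))\:.
\end{equation}
Assume that $E$ has a first zero in $(t',t_{n+1}]$. At this zero, the modes in $\Omega_{\max(n-1,0)}$ give $\E \geq Y \geq c\,\sigma_n^4$. This contradicts $\E \leq \sigma_n^3$. Hence $E>0$ on $[t',t_{n+1}]$.

On $\Omega_i$, the number $-p_3$ lies strictly between $A(t_i)$ and $A(t_{i+1})$. So the sets $\Omega_i$ are disjoint. At time $t_{n+1}$, the modes in $\Omega_i$ satisfy $f \geq 1/2$ and, by~\eqref{steps}, $k \geq \frac14(\sigma_i+\cdots+\sigma_n)$. Comparing with the upper bound for $Y$ in Lemma~\ref{lembounds}\,(ii), we obtain the key inequality
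\begin{equation} \label{key}
c \sum_{0 \leq i \leq l \leq n} \sigma_i^3\,\sigma_l \;\leq\; Y(t_{n+1}) \;\leq\; C\,\sigma_{n+1}^4\,\log\sigma_{n+1}\:.
\end{equation}
Keeping a single term with $i=l$ gives
\begin{equation} \label{nodrop}
\sigma_{n+1} \geq c\,\sigma_i\,(\log\sigma_i)^{-1/4} \qquad \text{for all } i \leq n\:.
\end{equation}
If $q_*$ is large, this implies $q_{n+1} \geq \bar q^{\,9/10}$, where $\bar q=\max_{i \leq n}q_i \geq q_*$. Thus $q_{n+1}$ is large, and $|Q| \leq 2\bar q \leq q_{n+1}^{5/4}$ up to time $t_{n+1}$. This completes the induction.

Now let $s$ be a large lower bound for all $\sigma_l$ with $l \geq n$. For $l \geq n+N$, inequality~\eqref{key} gives $\sigma_l^4\log\sigma_l \geq cN^2s^4$. Choosing $N$ as a large multiple of $\sqrt{\log s}$, we conclude that $\sigma_l \geq 2s$ for all $l \geq n+N$. These $N$ steps take a time of at most $N/s$. Repeating the argument with $2s, 4s, \ldots$, we find that $\sigma_l \to \infty$ and
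\[ \sum_{l \geq n} \frac{1}{\sigma_l} \leq C\,\frac{\sqrt{\log s}}{s}\:. \]
So the times $t_n$ converge and $Q \to +\infty$. Their limit must be $t_*$. By~\eqref{nodrop} we may take $s=c\,\sigma_n(\log\sigma_n)^{-1/4}$. Thus for $t \in [t_n,t_{n+1}]$,
\[ \frac{1}{2\sigma_n} \leq t_*-t \leq C\,\frac{(\log\sigma_n)^{3/4}}{\sigma_n}\:. \]

On the same interval, $E \leq C\sigma_n^2$. For $n \geq 1$, the identity~\eqref{id} gives $EQ_K \geq Y-\E \geq c\,\sigma_n^4$, where $K$ belongs to $q_n$. Since $0<Q_K \leq C\sigma_n^2\log\sigma_n$, it follows that $E \geq c\,\sigma_n^2/\log\sigma_n$. Eliminating $\sigma_n$ gives the bounds in~(b$_+$). Finally, $\int f\,d\nu \geq c\,\sigma_{n-1}^3 \to \infty$.
\end{proof}

\subsection{Proofs of the Results for Homogeneous Fields}
\begin{proof}[Proof of Theorem~\ref{thmclass}]
If $|Q|$ reaches $q_*$, then Proposition~\ref{prpreturn} and the symmetry $J \to -J$ give (b$_+$) or (b$_-$). Otherwise, Lemma~\ref{lembounds} bounds $E$ and the pair density, and $t_*=\infty$ by Proposition~\ref{prplocal}.

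Suppose that (b$_+$) holds, and take $q_*$ valid for all nearby sources. Choose $q_0 \geq q_*$ with $q_0>1+\sup(-Q)$, and $t<t_*$ with $Q(t)>q_0+1$. For a sufficiently close source, $Q$ changes by less than one up to time $t$. It therefore reaches $q_0$ before it reaches $-q_0$, and Proposition~\ref{prpreturn} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmblow}]
Assume that the solution is global and that $\E$ is a negative constant for large times. By the previous proof, $Q$ and $E$ are bounded. Fix $K$ with $L_K>0$. Then $Q_K$ is bounded, and~\eqref{id} gives
\[ 0 \leq Y \leq \E+EQ_K\:. \]
This shows both that $Y$ is bounded and that $|E|$ is bounded away from zero for large times. By symmetry we may assume that $E$ is eventually positive. This contradicts Lemma~\ref{lemanalytic}, and proves the second claim.

Let now $J \geq 0$ and $J \not\equiv 0$. By Proposition~\ref{prplocal}, $E$ is positive immediately after $\inf\supp J$. As long as it stays positive, $\E=-\int EJ$ is negative and non-increasing. Since $\E \geq 0$ at every zero of $E$, no zero can occur. Thus $E>0$ and $\E<0$ up to $t_*$. By the second claim $t_*<\infty$, and we are in case~(b$_+$).
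\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmglobal}]
We use a shooting argument. By Theorem~\ref{thmblow}, the sources $\pm J_1$ lead to (b$_\pm$). For large $s$, the solutions for $\pm J_1(\,\cdot+s)$ blow up before $J$ is switched on. By causality, $J\pm J_1(\,\cdot+s)$ also lead to (b$_\pm$). Hence the two sets of parameters $\lambda \in [-1,1]$ for which (b$_+$), respectively (b$_-$), occurs contain $1$, respectively $-1$. They are disjoint, and they are open by Theorem~\ref{thmclass}. As the interval is connected, some $\lambda$ leads to~(a).
\end{proof}

The logarithms in Theorem~\ref{thmclass} are probably not optimal. If one formally combines $Q \approx E\log E/(12\pi^2)$ with $\ddot Q \approx E^2/(2\pi^3)$, which is twice Schwinger's rate, one is led to $E \sim 2\pi\Lambda/(t_*-t)^2$. We do not prove this sharper law.

\section{Localized Sources} \label{secloc}
Theorem~\ref{thmloc} follows once we know that a smooth solution of~\eqref{field} is determined in a past cone by the source in that cone. We now prove this auxiliary fact. The letters $k,q,u,z$ take on new meanings. All potentials vanish for $x^0 \leq 0$, and by causality we may assume that they have compact support.

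\subsection{The Linear Response of the Sea}
For $z \geq 0$, let $T_z$ have the Fourier transform $\delta(k^2-z)\,\Theta(-k^0)$, and let $S_z^\wedge,S_z^\vee$ be the retarded and advanced Green's functions of $-\Box-z$.

\begin{Lemma} \label{lemstruct}
On a given compact subset of $M \times M$, there are $z_1>0$ and smooth matrix functions $\Gamma_0,\Gamma_1$ such that
\begin{equation} \label{struct}
\begin{split}
P &= V_0\,i\slashed{\partial}T_0+\Gamma_0\,T_0+\Gamma_1\,T_{z_1}+W\:,\\
s^\bullet &= V_0\,i\slashed{\partial}S^\bullet_0+\Gamma_0\,S^\bullet_0+\Gamma_1\,S^\bullet_{z_1}+W^\bullet \qquad (\bullet=\wedge,\vee)\:.
\end{split}
\end{equation}
The remainders have any prescribed finite order of differentiability, and $W^\bullet$ is supported in the corresponding cone. All coefficients and remainders, as well as $P-H$, depend smoothly on parameters in the potential.
\end{Lemma}
\begin{proof}
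By~\eqref{transport}, $(\D-m)H$ consists of smooth terms and a smooth multiple of $T^{(N)}$. To treat the second variable, consider the formal series $\mathcal{K}=s^{-2}e^{-\xi^2/4s}\sum_n V_ns^n$. Equations~\eqref{transport} state that $(\partial_s+\D^2-m^2)\,\mathcal{K}=0$. The commutator $\D\mathcal{K}-\mathcal{K}\D$ is a formal solution of the same form, and its coefficient of order zero vanishes on the diagonal. So it is zero. Consequently, $H(\D-m)$ also consists of smooth terms and smooth multiples of $T^{(N)}$ and its derivatives.

Thus $P-H$ solves inhomogeneous Dirac equations in both variables, whose right sides are as regular as we wish and depend smoothly on parameters. For $x^0,y^0<0$ it equals its vacuum value. Energy estimates give the claims for $P-H$. Replacing $T^{(0)}$ by $S^{(0)}=S_0^\bullet$ and $T^{(1)}$ by $S^{(1)}=\partial_zS^\bullet_z|_{z=0}$ in $H$ gives Hadamard's parametrix for $s^\bullet$ (see~\cite[Chapter~2]{BGP}), whose remainder is treated in the same way.

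Finally, $\partial_iT^{(1)}=-\frac12\xi_iT^{(0)}$ and $T_z=T^{(0)}+z\,\phi(z\xi^2)\,T^{(1)}+\text{smooth}$, with $\phi$ entire and $\phi(0)=1$. The same relations hold for $S$, without the smooth term. For small $z_1$ we can use them to eliminate $T^{(1)}$ and $S^{(1)}$.
\end{proof}

We take Fourier transforms $\hat a(q)=\int a(x)\,e^{iqx}d^4x$ on the plane $\im q=(\rho,0,0,0)$ with $\rho \geq 3$, and we write $|q|$ for the norm in $\mathbb{C}^4$. Factorizing $q^2-z$ in $q^0$ shows that
\begin{equation} \label{qlow}
|q^2-z| \geq \rho\,|q| \qquad (z \geq 0)\:.
\end{equation}
The next formula is a Feynman parameter version of the first order light-cone expansion~\cite{F99}.

\begin{Lemma} \label{lemfeyn}
Let $z',z'' \geq 0$ and $u \in C^\infty_0(M)$. For spacelike $\xi=x-x'$,
\[ \big( S^\wedge_{z'}\,u\,T_{z''}+T_{z'}\,u\,S^\vee_{z''} \big)(x,x')
= -\frac{1}{16\pi^3}\int\frac{d^4q}{(2\pi)^4}\,\hat u(q)\int_0^1 e^{-iq(x'+\tau\xi)}\,K_0\big( \sqrt{z}\sqrt{-\xi^2} \big)\,d\tau\:, \]
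where $z=(1-\tau)z'+\tau z''-\tau(1-\tau)\,q^2$ and $K_0$ is the modified Bessel function.
\end{Lemma}
\begin{proof}
It suffices to treat $u(y)=e^{-iqy}$. Both sides are then holomorphic for $\im q^0>0$ and $\im\xi^0>0$, so we may take $q^0$ and $\xi^0$ imaginary. Closing the $k^0$-contour to the left shows that the left side equals
\[ -\frac{e^{-iqx'}}{2\pi}\int\frac{d^4k_E}{(2\pi)^4}\:\frac{e^{-ik\xi}}{(z'-k^2)\,(z''-(k-q)^2)}\:, \]
where $k^0$ runs over the imaginary axis. We combine the denominators with the parameter $\tau$ and shift $k$ by $\tau q$. The claim follows from the Euclidean integral $\int e^{-ik\xi}(z-k^2)^{-2}\,d^4k_E = 2\pi^2K_0(\sqrt{z}\sqrt{-\xi^2})$.
\end{proof}

Put $\|a\|=\|\hat a\|_{L^2}$ and $\tn{a}=\big\||q|\log|q|\;\hat a\big\|_{L^2}$. We call a linear operator $\Rem$ {\em subordinate} if for each $\chi \in C^\infty_0(M)$ we have $\|\chi\Rem\chi a\| \leq C\tn{a}$, with $C$ independent of $\rho$. The basic example is
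\begin{equation} \label{op}
a \mapsto \big[ \mathfrak{s}(i\partial)\big( g(x,\cdot)\,a \big) \big](x) \qquad \text{with} \quad g \in C^{12}\:,\quad |\mathfrak{s}(q)| \leq C|q|\log|q|\:.
\end{equation}
To see that it is subordinate, cut off $g$ and write it as a Fourier integral. A real shift $q \to q+p$ increases the weight $|q|\log|q|$ by a factor of at most $(1+|p|)^2$, which is integrable against $|\hat g|$.

\begin{Prp} \label{prpresponse}
The derivative of the current at $\A$ is $\mathcal{L}+\Rem$. Here $\Rem$ is subordinate, locally uniformly in parameters, and $\mathcal{L}$ has the symbol
\[ \frac{\log(-q^2)}{12\pi^2}\,\big( q^2g^{il}-q^iq^l \big)+c_1\,q^2g^{il}+c_2\,q^iq^l \]
with universal constants $c_1,c_2$.
\end{Prp}
\begin{proof}
The variation of~\eqref{Pdef} is $\delta P=-s^\wedge\slashed{a}P-P\slashed{a}s^\vee$. We insert~\eqref{struct}, set $x'=x-\varepsilon e_1$, and take the finite parts of $\delta P(x,x')$ and $\delta H(x,x')$ separately.

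{\em Terms containing a remainder.} These are continuous at $x'=x$. The product of $W$ with a derivative of order at most one of $S_z^\bullet$ is of the form~\eqref{op} by~\eqref{qlow}. Each term containing $W^\bullet$ has a kernel $g(x,y)$ or $g(x,y)\,\partial^\alpha T_z(\pm(x-y))$ with $|\alpha| \leq 1$, where $g \in C^{12}$ vanishes for $x^0<y^0$. By this support property, $g\,e^{-\rho(x^0-y^0)}$ is locally bounded in $C^{12}$, uniformly in $\rho$. After a cutoff, the Fourier transform of $\partial^\alpha T_z$ grows at most linearly in the real momentum. The argument following~\eqref{op}, applied to $e^{-\rho x^0}a$, shows that these terms are subordinate.

{\em Products of singular terms.} These combine to the expression in Lemma~\ref{lemfeyn}, with $d \leq 2$ derivatives acting on $x,x'$. The test function is $u=g(x,\cdot,x')\,a$ with a smooth coefficient $g$, which is not differentiated. We use
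\[ -2K_0\big( \sqrt{z}\sqrt{-\xi^2} \big) = \big( 1-\tfrac14z\xi^2+\cdots \big)\log(-z\xi^2)+(\text{entire in } z\xi^2)\:. \]
The differentiated $\tau$-integral is therefore $e^{-iqx}$ times
\[ \sum_{n=1}^d \varepsilon^{-n}\,\pi_n(q)+\pi_0(q)\log\varepsilon+\mathfrak{s}(q)+O\big( \varepsilon^{1/2}|q|^C \big)\:. \]
Here $\pi_n$ is a polynomial of degree at most $d-n$. Moreover, $\mathfrak{s}=\int_0^1(\pi\log z+\pi')\,d\tau$ with polynomials $\pi,\pi'$ in $(\tau,q)$ of degree at most $d$ in $q$. The error bound follows from the series if $\varepsilon|q| \leq 1$, and otherwise from the bounds for $K_0$ and its derivatives in the right half plane.

By~\eqref{qlow}, $\tau(1-\tau) \leq |z| \leq C|q|^2$. Hence $|\mathfrak{s}| \leq C|q|^d\log|q|$. The negative powers of $\varepsilon$, multiplied by the Taylor expansion of $g$ in $x'$, contribute differential operators of order at most $d-1$. So everything is subordinate except for the term $\mathfrak{s}$ with $d=2$.

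In this term $z=-\tau(1-\tau)q^2$, and the coefficient is $V_0(x,y)\,V_0(y,x)=1$. Applying $\partial_{x^r}\partial_{x'^s}$, the factor of $\log z$ at $\xi=0$ is
\[ -\frac{\tau(1-\tau)}{32\pi^3}\,\big( q_rq_s+\tfrac12q^2g_{rs} \big)\:. \]
Contracting with $2\pi\Tr(\gamma^i\gamma^r\gamma^l\gamma^s)$ and integrating over $\tau$ gives the stated logarithmic term, plus a universal quadratic polynomial.

{\em The parametrix.} The finite part of $H$ is a polynomial of dimension three in $m$ and the derivatives of $\A$. Its variation is a universal second order operator plus a first order operator, and the latter is subordinate.

It remains to identify the quadratic polynomial. For $m=0$ and $\A=0$, all subordinate terms above vanish. So $\mathcal{L}$ is the full response of the massless vacuum, which is Lorentz covariant. This fixes the form of the polynomial.
\end{proof}

\subsection{Uniqueness in a Cone}
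\begin{Prp} \label{prpunique}
Let $\A$ and $\A'$ be smooth solutions of~\eqref{field} near a closed past cone $D$, with sources that agree on $D$. Then their field tensors agree on $D$.
\end{Prp}
\begin{proof}
After retarded gauge transformations and cutoffs, both potentials have compact support and are divergence-free on $D$. Put $a=\A'-\A$, and choose $\chi \in C^\infty_0(M)$ equal to one on $\supp a$ and on $D \cap \{x^0 \geq 0\}$. We integrate Proposition~\ref{prpresponse} along the segment from $\A$ to $\A'$. This gives
\[ Z(i\partial)\,a=\chi\Rem\chi a \quad \text{on } D\:,\qquad Z(q)=q^2\Big( \kappa_0-c_1-\frac{\log(-q^2)}{12\pi^2} \Big)\:, \]
with a subordinate operator $\Rem$. The current and $\mathcal{L}$ are causal, so $\Rem$ is causal too: it preserves the property of vanishing on $D$.

For large $\rho$, \eqref{qlow} gives $|Z(q)| \geq c\,\rho\,|q|\log|q|$. By Lorentz invariance, $1/Z$ is holomorphic and bounded wherever $\im q$ is future-directed, timelike and of length at least $\rho$. By the Paley--Wiener theorem, the multiplier $G$ with symbol $1/Z$ is causal. Therefore $\mathcal{T}=G\chi\Rem\chi$ is causal, and $\tn{\mathcal{T}a'} \leq (C/\rho)\,\tn{a'}$ for all $a'$. From $a=\mathcal{T}a$ on $D$ we get $a=\mathcal{T}^na$ on $D$ for every $n$. Taking $\rho>C$ and $n \to \infty$ shows that $a=0$ on $D$.
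\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmloc}]
Assume that such a solution exists. For $t<t_*$, its source agrees with the homogeneous source in the past cone of $(t,\vec 0)$. By Lemma~\ref{lemreduce} and Proposition~\ref{prpunique}, its electric field at $(t,\vec 0)$ has modulus $|E(t)|$. This diverges as $t \to t_*$ by Theorem~\ref{thmclass}, a contradiction.

For the last claim, take a small multiple of a fixed pulse $J \geq 0$, so that $t_*<\infty$ by Theorem~\ref{thmblow}. Choose $\vec V(\vec x)=\vec V_1(\vec x/R)$ with $R=\max(1,t_*)$, where $\vec V_1$ is a fixed divergence-free field of compact support which equals $e_3$ on the unit ball.
\end{proof}

\end{document}
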